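\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\BR}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\Ga}{\Gamma}
\newcommand{\oG}{\overline{\Gamma}}
\newcommand{\dG}{\partial\Gamma}
\newcommand{\ddG}{\partial^2\Gamma}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\End}{\operatorname{End}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{exam}[prop]{Example}
\numberwithin{equation}{section}

\title[A Langlands classification for hyperbolic groups]{A Langlands classification at the critical exponent for unitary representations of hyperbolic groups}
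\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We develop a Patterson--Sullivan theory for arbitrary non-tempered unitary representations of a hyperbolic group, with no positivity assumption on matrix coefficients. We classify the irreducible representations whose Poincar\'e series of squared coefficients has a pole at its critical exponent. They are exactly the Langlands quotients of twisted boundary representations with a positive Knapp--Stein operator. The boundary representation is unique and has finite rank, and the operator is given by an ergodic geodesic current. These representations satisfy asymptotic Schur orthogonality relations and a counting theorem of Roblin type. Every non-tempered unitary representation is a direct sum of such quotients and of a part that is negligible at the critical exponent.
\end{abstract}

\maketitle

{\small\textbf{Key words:} hyperbolic groups, Poincar\'e series, Patterson--Sullivan theory, complementary series, Knapp--Stein operators, Schur orthogonality.}

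\tableofcontents

\section{Introduction}

The spectral gap of a unitary representation is governed by the size of its matrix coefficients. For a simple Lie group of rank one, this size can be read from a classification: a non-tempered irreducible representation comes from a unique representation on the boundary, twisted by a positive parameter, and the parameter is the rate of growth.

For a non-elementary hyperbolic group, the whole unitary dual admits no such description, since it is not countably separated \cite{Gl,Th}. Boucher \cite{Bo2} proposed to recover part of the Lie theory from Poincar\'e series. He considers cyclic representations with a pointwise non-negative coefficient, computes their mixing rate, and shows that each weakly contains a boundary complementary series. He expects these series to be irreducible, and to be actual subrepresentations under a condition on the Poincar\'e series.

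Here we work with all unitary representations, and use the squared modulus of the coefficients in place of positivity. We show that a pole of the Poincar\'e series always comes from an irreducible subrepresentation of boundary type, and we classify the representations that arise.

\subsection{Boundary representations}

Representations on the boundary were studied for free groups by Fig\`a-Talamanca and Picardello \cite{FP}. Irreducibility of the Koopman representation of a Patterson--Sullivan measure is due to Bader and Muchnik \cite{BM} and Garncarek \cite{Ga}. Boyer and Garncarek \cite{BG} proved asymptotic Schur relations for it; see \cite{KY} for Lie groups. The spherical complementary series were constructed in \cite{Bo1,BP}, and Boyer and Picaud \cite{BP} proved Schur relations for them. These results all start from a given representation on the boundary. Our main task is the converse one, of finding the boundary model of an abstract representation.

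Two earlier constructions are close to ours. For tempered representations of free groups, Kuhn and Steger \cite{KS} and Hebisch, Kuhn and Steger \cite{HKS} study realizations inside representations of $\cC(\dG)\rtimes\Ga$. The Hilbert--Schmidt condition below is an analogue of the finite trace condition of \cite{HKS}. Vector-valued Patterson--Sullivan measures for positive representations appear in \cite{CDST} and \cite{Bo2}. Ours take values in positive operators.

\subsection{Two examples: rank one Lie groups and orbit counting}

Let $G$ be a simple Lie group of rank one with minimal parabolic subgroup $MAN$. A non-tempered irreducible unitary representation of $G$ is the Langlands quotient attached to a unique pair, formed by a finite-dimensional irreducible representation of $M$ and a parameter $\alpha>0$. A pair occurs exactly when the Knapp--Stein operator defines a semidefinite form \cite[Chapters VIII and XVI]{Kn}. With a suitable normalisation of $\alpha$, the squared $K$-finite coefficients have integral $\asymp e^{\alpha r}$ on balls of radius $r$. So the associated Poincar\'e integral has a pole for \emph{every} such representation.

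Now let $\Lambda$ be a subgroup of a discrete group of isometries $\Ga$ of a CAT$(-1)$ space. The function $\one_\Lambda$ is a coefficient of $\ell^2(\Ga/\Lambda)$, and its Poincar\'e series is that of $\Lambda$. The work of Patterson, Sullivan and Roblin \cite{Pa,Su,Ro} describes it through a conformal density and a Bowen--Margulis measure. When this measure is finite and mixing, orbits grow like a constant times $e^{\delta_\Lambda r}$, and the constant involves the inverse of its mass.

We show that these two pictures combine into one that holds for all unitary representations of a hyperbolic group.

\subsection{Statement of results}

As in \cite{Bo2}, $\Ga$ is a non-elementary hyperbolic group with a left-invariant distance $d$ that is roughly geodesic, strongly hyperbolic and quasi-isometric to a word distance. Every such group has one \cite{NS}. We write $|g|=d(e,g)$ and $S_n=\{g:n\le |g|<n+1\}$, and $\delta$ is the critical exponent of $\Ga$. The Gromov product at $e$ is $(x|y)$, and $b_x(g)=|g|-2(x|g)$ is the Busemann cocycle.

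\subsubsection{Critical exponent}

For a unitary representation $(\pi,\cH)$ put
$$\cP(v,w;s)=\sum_{g\in\Ga}e^{-s|g|}\,|\la\pi(g)v,w\ra|^2 .$$
Let $\alpha(\pi)\in[0,\delta]$ be the infimum of the $s>0$ such that $\cP(v,v;s)<\infty$ for a dense set of vectors $v$.

\begin{thm}\label{thm:exp}
One has $\alpha(\pi)=0$ if and only if $\pi$ is tempered. There is $C=C(\Ga,d)$ such that, for every $\alpha>0$ with $\alpha\ge\alpha(\pi)$ and all $v,w,n$,
\begin{equation}\label{eq:unif}
\sum_{g\in S_n}|\la\pi(g)v,w\ra|^2\le C(1-e^{-\alpha})^{-2}e^{\alpha(n+1)}\|v\|^2\|w\|^2 .
\end{equation}
If $v$ is cyclic, then $\alpha(\pi)=\inf\{s>0:\cP(v,v;s)<\infty\}$.
\end{thm}

This preliminary result uses the method of Cowling, Haagerup and Howe \cite{CHH}; see \cite{Ok,SW,Cow} for related estimates. It implies that the average of $\pi$ over any set $S$ contained in the ball of radius $r$ has norm at most $C_\alpha e^{\alpha r/2}|S|^{-1/2}$. It also shows that, when $\alpha(\pi)>0$, the series $\cP$ grows at most like a simple pole at $\alpha(\pi)$.

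\begin{defn}
A representation $\pi$ with $\alpha=\alpha(\pi)>0$ is \emph{positively recurrent} if $\limsup_{s\downarrow\alpha}(s-\alpha)\cP(v,w;s)>0$ for some $v,w\in\cH$.
\end{defn}

\subsubsection{Critical exponent and boundary representations}

A \emph{boundary representation} $(\sigma,\cK)$ is a covariant representation of $(\cC(\dG),\Ga)$, with $\Ga$ acting unitarily. Irreducibility and equivalence refer to both actions. We write $\cK=\int^\oplus\cK_\xi\,d\nu(\xi)$, with $\nu$ a quasi-invariant probability measure and all fibres non-zero. For $s\in\BC$ put
$$\sigma_s(g)=e^{-\frac s2 b_\bullet(g)}\sigma(g).$$
A \emph{Knapp--Stein operator of order $\alpha>0$} is a bounded operator $K$ on $\cK$ such that
\begin{enumerate}
\item $K\sigma_\alpha(g)=\sigma_{-\alpha}(g)K$ for all $g\in\Ga$;
\item $\one_AK\one_B$ is Hilbert--Schmidt for all disjoint closed $A,B\subset\dG$.
\end{enumerate}
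A \emph{current} is a $\Ga$-invariant Radon measure $m$ on $\ddG=\{(\xi,\eta):\xi\ne\eta\}$. We write $\|m\|$ for the mass of the corresponding invariant measure of the geodesic flow (Subsection \ref{ss:flow}).

\begin{thm}\label{thm:KS}
Let $\sigma$ be an irreducible boundary representation with a non-zero Knapp--Stein operator of some order. Then almost all fibres $\cK_\xi$ have the same finite dimension $q$. There are an ergodic current $\rho\,\nu\otimes\nu$ and a measurable field of unitaries $U(\xi,\eta):\cK_\eta\to\cK_\xi$ such that, for every $\alpha>0$, the Knapp--Stein operators of order $\alpha$ are the scalar multiples of the self-adjoint operator
$$K_\alpha F(\xi)=\int_{\eta\neq\xi} e^{-\alpha(\xi|\eta)}\sqrt{\rho(\xi,\eta)/q}\;U(\xi,\eta)F(\eta)\,d\nu(\eta).$$
\end{thm}

A \emph{unitary Langlands datum} is a pair $(\sigma,\alpha)$, where $\sigma$ is irreducible and has a non-zero positive Knapp--Stein operator $K$ of order $\alpha$. The form $\la KF,F'\ra$ is then invariant under $\sigma_\alpha$. Its Hausdorff completion is a unitary representation $\cL(\sigma,\alpha)$, the \emph{Langlands quotient}. Our main result is the following.

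\begin{thm}\label{thm:class}
The map $(\sigma,\alpha)\mapsto\cL(\sigma,\alpha)$ is a bijection from the equivalence classes of unitary Langlands data onto the equivalence classes of positively recurrent irreducible unitary representations of $\Ga$. Moreover $\alpha(\cL(\sigma,\alpha))=\alpha$.
\end{thm}

\begin{exam}
The following irreducible representations are positively recurrent, by the purely exponential growth of quasi-convex groups \cite{Coo}.
\begin{enumerate}
\item Finite-dimensional ones, with $\alpha=\delta$.
\item The representations $\ell^2(\Ga/\Lambda)$, for $\Lambda$ non-elementary, quasi-convex and equal to its commensurator. Here $\alpha=\delta_\Lambda$.
\item The natural complementary series $\pi_s$ of \cite{Bo2}, when they exist. Here $\sigma$ is the Koopman representation of the Patterson--Sullivan measure, $\alpha=(2s-1)\delta$, and $K$ has kernel $e^{2(1-s)\delta(\xi|\eta)}$.
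\end{enumerate}
\end{exam}

\subsubsection{Orthogonality and counting}

Let $(\pi,\cH)=\cL(\sigma,\alpha)$, let $Q:\cK\to\cH$ be the canonical map, and put
$$\mu(f)=QfQ^*\quad(f\in\cC(\dG)),\qquad m=e^{2\alpha(\xi|\eta)}\|K(\xi,\eta)\|_2^2\;\nu\otimes\nu .$$
These are the Patterson--Sullivan measure and the Bowen--Margulis current of $\pi$. The operator $\mu(\one)$ is injective, because $Q$ has dense range.

\begin{thm}\label{thm:schur}
For all $v,v',w,w'\in\cH$ and $f_1,f_2\in\cC(\oG)$,
\begin{multline*}
\lim_{R\to\infty}\frac1R\sum_{|g|\le R}e^{-\alpha|g|}f_1(g)f_2(g^{-1})\la\pi(g)v,w\ra\overline{\la\pi(g)v',w'\ra}\\
=\frac{1}{\|m\|}\la\mu(f_2)v,v'\ra\la\mu(f_1)w',w\ra .
\end{multline*}
If the second coefficient is taken in $\cL(\sigma',\alpha)$ with $\sigma'\not\simeq\sigma$, the limit is zero.
\end{thm}

So $\|m\|$ plays the part of the dimension in Schur's relations. The average can be removed, up to a period.

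\begin{thm}\label{thm:count}
There is $p=p(\pi)\ge0$ with the following property. For non-zero $v,w\in\cH$ put
$$B(r)=e^{-\alpha r}\sum_{|g|\le r}|\la\pi(g)v,w\ra|^2,\qquad \beta=\frac{\la\mu(\one)v,v\ra\la\mu(\one)w,w\ra}{\alpha\|m\|}>0 .$$
If $p=0$, then $B(r)\to\beta$. If $p>0$, then for all $r$ outside a countable set $B(r+kp)$ converges as $k\to\infty$, to a $p$-periodic function of $r$ with mean $\beta$. In both cases $B(r)\asymp1$ for large $r$.
\end{thm}

A period is unavoidable for free groups with their word distance. For negatively curved closed surfaces $p$ is always zero (Remark \ref{rem:surf}).

\subsubsection{Arbitrary unitary representations}

\begin{thm}\label{thm:dec}
Let $\pi$ be any unitary representation with $\alpha=\alpha(\pi)>0$. Then
$$\pi\simeq\pi_0\oplus\bigoplus_{i}\cL(\sigma^{i},\alpha),$$
where the sum may be empty, and every coefficient $\phi$ of $\pi_0$ satisfies
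$$\frac1R\sum_{|g|\le R}e^{-\alpha|g|}|\phi(g)|^2\longrightarrow0 .$$
The residue $\lim_{s\downarrow\alpha}(s-\alpha)\cP(v,w;s)$ exists for all vectors $v,w$ of $\pi$.
\end{thm}

\begin{cor}\label{cor:disc}
Let $\phi$ be a positive definite function with $\sum_{|g|\le r}|\phi(g)|^2\asymp e^{\alpha r}$ for some $\alpha>0$. Then its cyclic representation $\pi_\phi$ contains an irreducible subrepresentation $\cL(\sigma,\alpha)$. In particular, if $|\phi(g)|\asymp e^{-t|g|}$ and $\Lambda$ is a quasi-convex subgroup with $\delta_\Lambda>2t$, then $\pi_\phi|_\Lambda$ has an irreducible subrepresentation.
\end{cor}

In contrast with the full dual, the part described here is tame.

\begin{cor}\label{cor:smooth}
Positively recurrent irreducible representations are classified up to equivalence by a Borel invariant $\pi\mapsto\chi_\pi\in\BC^\Ga$.
\end{cor}

\begin{rem}
We do not classify tempered representations, nor the part $\pi_0$. For $\pi_0$ we prove negligibility only on average. As for Lie groups, positivity of $\pm K_\alpha$ is a criterion that remains to be decided for each $\sigma$. The boundary representations of \cite{Bo2} are built from $\phi$ and not from $|\phi|^2$, and we do not claim that they always agree with ours.
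\end{rem}

\subsection{Organisation of the paper}

Section \ref{s:prelim} contains the counting estimates and the proof of Theorem \ref{thm:exp}. In Section \ref{s:KS} we study Knapp--Stein operators by a Hopf argument with operator coefficients, and prove Theorem \ref{thm:KS}. Theorems \ref{thm:schur} and \ref{thm:count} are proved in Section \ref{s:orth}. In Section \ref{s:class} we construct the Patterson--Sullivan measure of an abstract representation, and deduce Theorems \ref{thm:class} and \ref{thm:dec} and the corollaries.

\subsection{Notations and symbols}

Hilbert spaces are separable, and inner products are linear in the first variable. We write $|u\ra\la u'|$ for the operator $w\mapsto\la w,u'\ra u$, and $\|\cdot\|_2$ for Hilbert--Schmidt and $\ell^2$ norms. Functions on $\oG=\Ga\cup\dG$ act on a boundary representation by restriction, and $\End(\sigma)$ is the commutant of the two actions. The symbols $\simeq$ and $\gtrsim$ between numbers allow a bounded additive error, and $\asymp$ allows a bounded multiplicative one.

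\section{Preliminaries}\label{s:prelim}

\subsection{Strong hyperbolicity and consequences}

By \cite{NS} the Gromov product extends to a continuous map $\oG\times\oG\to[0,\infty]$, which is infinite exactly on the diagonal of $\dG$. For $x\in\Ga$ one has $b_x(g)=|g^{-1}x|-|x|$. Direct computation and continuity give, for $x,y\in\oG$,
\begin{gather}
(g^{-1}x|g^{-1})=|g|-(x|g),\qquad b_x(gh)=b_x(g)+b_{g^{-1}x}(h),\label{eq:id1}\\
2(g^{-1}x|g^{-1}y)=2(x|y)+b_x(g)+b_y(g).\label{eq:id2}
\end{gather}
Two closed subsets of $\oG$ are \emph{separated} if they have no common point in $\dG$. The Gromov product is then bounded on their product. For $f\in\cC(\oG)$, compactness shows that
$$\operatorname{osc}_f(k)=\sup\{|f(x)-f(y)|:(x|y)\ge k\}\longrightarrow0\qquad(k\to\infty).$$

\begin{lem}\label{lem:count}
For each $c\ge0$ there is $C$ such that, for all $x,y\in\oG$ and $0\le j\le n$, at most $C$ elements $g\in S_n$ satisfy
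$$(x|g)\ge n-j-c\quad\text{and}\quad(y|g^{-1})\ge j-c .$$
In particular, at most $C$ elements $g\in S_n$ satisfy $(x|g)\ge n-c$.
\end{lem}

\begin{proof}
Cut a rough geodesic to write $g=uv$ with $|u|\simeq n-j$ and $|v|\simeq j$. Then $(u|g)\simeq|u|$, so $(u|x)\gtrsim n-j$ by hyperbolicity. Two elements $u,u'$ obtained in this way satisfy $(u|u')\gtrsim n-j$, so they lie at bounded distance. The same argument applies to $v^{-1}$ and $y$.
\end{proof}

\subsection{The geodesic flow}\label{ss:flow}

Let $\Omega=\{(x,y,t)\in\oG\times\oG\times\BR:(x|y)<\infty\}$, with the action
$$g(x,y,t)=(gx,gy,t+b_x(g^{-1})).$$
This action is proper. Indeed, if $z=(x,y,t)$ and $g^{-1}z$ lie in a given compact set, then $b_x(g)$ is bounded, and so is $b_y(g)$ by \eqref{eq:id2}. Hence $(x|g),(y|g)\gtrsim|g|/2$, and $|g|$ is bounded by hyperbolicity.

Call $(x,y,t)$ \emph{admissible} if $2(x|y)-|y|\le t\le|x|$, where $|\xi|=\infty$ for $\xi\in\dG$. For such a triple $z$, a rough geodesic from $y$ to $x$ contains a point $g$ with $b_x(g)\simeq-t$. Then $g^{-1}z$ lies in a fixed compact set. Take $\omega_0\in\cC_c(\Omega)$ non-negative and equal to $1$ on that set, and put $\omega=\omega_0/\max(1,\sum_g\omega_0\circ g)$. Then $\omega\in\cC_c(\Omega)$ and
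\begin{equation}\label{eq:omega}
\sum_{g\in\Ga}\omega(gz)=1\qquad\text{for every admissible }z .
\end{equation}

All points of $\mathcal G=\ddG\times\BR$ are admissible. The geodesic flow is translation in $t$. Let $m$ be a current. By unfolding, the integral $\int\omega h\,dm\,dt$ of a $\Ga$-invariant function $h$ on $\mathcal G$ does not depend on the choice of $\omega$ satisfying \eqref{eq:omega}. It is therefore invariant under the flow. We put $\|m\|=\int\omega\,dm\,dt<\infty$.

\subsection{Summation estimates}

The next lemma is a form of Haagerup's inequality; compare \cite{Boy}. It applies to boundary representations, and to the regular representation $\lambda$ with $\cC(\oG)$ acting by multiplication.

\begin{lem}\label{lem:sum}
Let $(\sigma,\cK)$ be a covariant representation of $(\cC(\oG),\Ga)$, and let $F,F'\in\cK$.
\begin{enumerate}
\item Let $a_g$, $g\in S_n$, be Borel functions such that $|a_g(x)|\le A_j$ whenever $j\le|g|-(x|g)<j+1$. Then
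$$\Big(\sum_{g\in S_n}|\la a_g\sigma(g)F,F'\ra|^2\Big)^{1/2}\le C\Big(\sum_{j=0}^nA_j\Big)\|F\|\|F'\| .$$
\item One has $\sum_{g\in S_n}\|\one_{\{(\bullet|g)\le k\}}\sigma(g)F\|^2\le C_k\|F\|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $j$ and let $Z_g=\{x:j\le|g|-(x|g)<j+1\}$. Then
$$|\la\one_{Z_g}a_g\sigma(g)F,F'\ra|^2\le A_j^2\,\|\one_{g^{-1}Z_g}F\|^2\,\|\one_{Z_g}F'\|^2 .$$
If $x\in Z_g$ and $y\in g^{-1}Z_g$, then $(x|g)\ge n-j-1$, and $(y|g^{-1})\ge j$ by \eqref{eq:id1}. By Lemma \ref{lem:count} the sets $g^{-1}Z_g\times Z_g$, $g\in S_n$, have bounded overlap. Integrate against the product of the spectral measures of $F$ and $F'$. The sum over $g$ is at most $CA_j^2\|F\|^2\|F'\|^2$, and the triangle inequality in $\ell^2(S_n)$ gives (1).

In (2), the term indexed by $g$ equals $\|\one_{\{(\bullet|g^{-1})\ge|g|-k\}}F\|^2$. These sets have bounded overlap by the last assertion of Lemma \ref{lem:count}.
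\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
For $s>0$ put $\lambda_s(g)=e^{-\frac s2b_\bullet(g)}\lambda(g)$. Since $e^{-\frac s2b_x(g)}=e^{s|g|/2}e^{-s(|g|-(x|g))}$, Lemma \ref{lem:sum} gives
\begin{equation}\label{eq:lam}
\|\lambda_s(f)\|\le C(1-e^{-s})^{-1}e^{s(n+1)/2}\|f\|_2\qquad\text{for $f$ supported in }S_n .
\end{equation}
Let $v$ be a unit vector with $P=\cP(v,v;s)<\infty$. Define $T:\BC[\Ga]\to\cH$ by $T\one_{x}=e^{-s|x|/2}\pi(x)v$. Then $T\lambda_s(g)=\pi(g)T$ and $|\la Th,v\ra|\le P^{1/2}\|h\|_2$. For $f\in\BC[\Ga]$ and $k\ge1$, Jensen's inequality gives
$$\|\pi(f)v\|^{2k}\le\la\pi(f^**f)^kv,v\ra=\la T\lambda_s(f^**f)^k\one_e,v\ra\le P^{1/2}\|\lambda_s(f^**f)\|^k .$$
If $s>\alpha(\pi)$, such vectors are dense in the unit sphere. Letting $k\to\infty$, we get
$$\|\pi(f)\|^2\le\|\lambda_s(f^*)\|\,\|\lambda_s(f)\| .$$
Now let $s\downarrow\alpha$. Then \eqref{eq:lam} and duality in $\ell^2(S_n)$ give \eqref{eq:unif}.

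If $\alpha(\pi)=0$, letting $s\downarrow0$ gives $\|\pi(f)\|\le\|\lambda(f)\|$, so $\pi$ is tempered. Conversely, if $\pi$ is tempered, Lemma \ref{lem:sum} with $a_g=1$ gives $\|\pi(f)\|\le C(n+1)\|f\|_2$ for $f$ supported in $S_n$. Hence $\alpha(\pi)=0$.

Finally, finiteness of $\cP(v,v;s)$ passes from $v$ to every vector of $\pi(\BC[\Ga])v$. With \eqref{eq:unif}, this proves the last assertion.
\end{proof}

\begin{cor}\label{cor:pairs}
If $\alpha>0$ and $\alpha\ge\alpha(\pi)$, then for all $n,n',k$,
$$\sum_{\substack{x\in S_n,\ y\in S_{n'}\\(x|y)\le k}}e^{-\alpha(|x|+|y|)}|\la\pi(x)v,\pi(y)w\ra|^2\le C_{k,\alpha}\|v\|^2\|w\|^2 .$$
\end{cor}

\begin{proof}
Put $g=y^{-1}x$. Then $|g|\le|x|+|y|$, and $|g|$ lies in $[n+n'-2k,n+n'+2]$. Moreover $(g|y^{-1})=|y|-(x|y)\ge n'-k$. By Lemma \ref{lem:count}, each $g$ arises from boundedly many pairs. Apply \eqref{eq:unif}.
\end{proof}

\section{Knapp--Stein operators}\label{s:KS}

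\subsection{Invariant kernels}

Let $(\sigma,\cK)$ be a boundary representation. In its disintegration,
$$\sigma(g)F(\xi)=D_g(\xi)^{1/2}c(g,\xi)F(g^{-1}\xi),\qquad D_g=\frac{dg_*\nu}{d\nu},$$
for a cocycle of unitaries $c(g,\xi):\cK_{g^{-1}\xi}\to\cK_\xi$. The algebra $\End(\sigma)$ consists of the bounded measurable fields $X$ with $X(\xi)=c(g,\xi)X(g^{-1}\xi)c(g,\xi)^*$.

A \emph{kernel} is a measurable field of Hilbert--Schmidt operators $L(\xi,\eta):\cK_\eta\to\cK_\xi$ that is locally square-integrable on $\ddG$ for $\nu\otimes\nu$. The group acts on kernels by
$$(g\cdot L)(\xi,\eta)=\big(D_g(\xi)D_g(\eta)\big)^{1/2}c(g,\xi)L(g^{-1}\xi,g^{-1}\eta)c(g,\eta)^* .$$
On Hilbert--Schmidt operators this is conjugation by $\sigma(g)$. Let $V(\sigma)$ be the space of invariant kernels. For $L\in V(\sigma)$, the measure $m_L=\|L\|_2^2\,\nu\otimes\nu$ is a current.

\begin{lem}\label{lem:KS}
Let $\alpha>0$. For $L\in V(\sigma)$, the kernel $e^{-\alpha(\xi|\eta)}L(\xi,\eta)$ defines a Knapp--Stein operator of order $\alpha$. Every such operator arises from a unique $L\in V(\sigma)$.
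\end{lem}

\begin{proof}
Let $E_k=\{k\le(\xi|\eta)<k+1\}$ and $O_g=\{\xi:(\xi|g)\ge|g|-c_0\}$. For $c_0$ large enough, $E_k$ is covered by the sets $O_g\times O_g$ with $||g|-k|\le c_0$: take $g$ on a rough ray to $\xi$. These $O_g$ have bounded overlap. By \eqref{eq:id2}, $g^{-1}$ maps $E_k\cap(O_g\times O_g)$ into the compact set $\{(\xi|\eta)\le3c_0+1\}$. So these pieces have bounded $m_L$-measure. The Cauchy--Schwarz inequality gives
$$\iint_{E_k}\|L(\xi,\eta)\|_2\|F(\eta)\|\|F'(\xi)\|\,d\nu\,d\nu\le C\sum_g\|\one_{O_g}F\|\|\one_{O_g}F'\|\le C'\|F\|\|F'\| .$$
Summing with the weights $e^{-\alpha k}$, we see that the integral converges absolutely and defines a bounded operator.

The relation $K\sigma_\alpha(g)=\sigma_{-\alpha}(g)K$ can be written
\begin{equation}\label{eq:inter}
\sigma(g)K\sigma(g)^{-1}=e^{-\frac\alpha2b_\bullet(g)}\,K\,e^{-\frac\alpha2b_\bullet(g)} .
\end{equation}
By \eqref{eq:id2}, at the level of kernels it says exactly that $e^{\alpha(\xi|\eta)}K(\xi,\eta)$ is invariant. This proves the first assertion.

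Conversely, let $K$ be a Knapp--Stein operator. The kernels of the operators $\one_AK\one_B$ glue to a kernel on $\ddG$, and so give an element $L\in V(\sigma)$. Let $T$ be the difference between $K$ and the operator defined by $L$. Then $\one_AT\one_B=0$ for disjoint closed $A,B$. Hence $T$ commutes with $\cC(\dG)$ and is a field of operators $T(\xi)$. Relation \eqref{eq:inter} for $T$ gives $\|T(\xi)\|\le e^{\alpha b_\xi(g)}\|T\|$ almost everywhere, for every $g$. Since $\inf_gb_\xi(g)=-\infty$, we get $T=0$.
\end{proof}

\subsection{A Hopf argument}

The next lemma adapts Hopf's argument, in the $L^2$ form of \cite{Cou}. It works with operator coefficients because the cocycle $c(g,\xi)$ does not depend on the other endpoint.

\begin{lem}\label{lem:hopf}
Let $m=\rho\,\nu\otimes\nu$ be a current. Let $\Phi(\xi,\eta)$ be a measurable field of operators on $\cK_\xi$, bounded in Hilbert--Schmidt norm, such that
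$$\Phi(\xi,\eta)=c(g,\xi)\Phi(g^{-1}\xi,g^{-1}\eta)c(g,\xi)^*\qquad m\text{-a.e., for all }g .$$
Then there is $X\in\End(\sigma)$ with $\Phi(\xi,\eta)=X(\xi)$ for $m$-almost every $(\xi,\eta)$.
\end{lem}

\begin{proof}
Let $\mathcal F$ be the Hilbert space of fields $\Psi(\xi,\eta,t)$ on $\mathcal G$ with the same equivariance, with norm $\|\Psi\|^2=\int\omega\|\Psi\|_2^2\,dm\,dt$. The operators $\mathcal U_s\Psi(\xi,\eta,t)=\Psi(\xi,\eta,t+s)$ are unitary, and they fix $\Phi$.

Fix $k$, and put $\rho_1=\min(\rho,1)$. Consider the finite measure $\rho_1(\xi,\eta)\rho_1(\xi,\eta')\,d\nu^{\otimes3}\,dt$ on the set where $(\xi|\eta)\le k$, $(\xi|\eta')\le k$ and $|t|\le1$. The map
$$\Delta\Psi(\xi,\eta,\eta',t)=\Psi(\xi,\eta,t)-\Psi(\xi,\eta',t)$$
is bounded from $\mathcal F$ to the corresponding $L^2$-space. We claim that $\Delta\mathcal U_s\Psi\to0$ as $s\to+\infty$, for all $\Psi\in\mathcal F$.

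Every $\Psi$ is the sum of the $\Ga$-translates of $\omega\Psi$. By properness, summing translates is bounded from $L^2$ of a compact set to $\mathcal F$. So it suffices to prove the claim for
$$\Psi(z)=\sum_g\chi(g^{-1}z)\,c(g,\xi)T(g^{-1}\xi)c(g,\xi)^*,\qquad z=(\xi,\eta,t),$$
where $\chi\in\cC_c(\mathcal G)$ and $T$ is a measurable field with bounded Hilbert--Schmidt norm.

At each point, boundedly many $g$ contribute to $\Delta\mathcal U_s\Psi$, and each satisfies $b_\xi(g)\simeq-s$. Gromov products are non-negative, so \eqref{eq:id2} for $(\xi,\eta)$ and $(\xi,\eta')$ gives $b_\eta(g),b_{\eta'}(g)\gtrsim s$. Using \eqref{eq:id2} again, $(g^{-1}\eta|g^{-1}\eta')\gtrsim s$. The two arguments of $\chi$ differ only in this coordinate. By uniform continuity $\Delta\mathcal U_s\Psi\to0$ uniformly, which proves the claim.

It follows that $\Delta\Phi=0$ for every $k$. So for almost every $\xi$, the field $\Phi(\xi,\cdot)$ is essentially constant on $\{\rho(\xi,\cdot)>0\}$. Let $X(\xi)$ be this constant, or $0$ if the set is null. Then $X$ is measurable, bounded and equivariant.
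\end{proof}

The lemma also holds with $\xi$ and $\eta$ exchanged. Applied to the Koopman representation of $\nu$, it holds for scalar functions.

\begin{prop}\label{prop:atom}
If $V(\sigma)\ne0$, then $\sigma$ contains an irreducible boundary representation.
\end{prop}

\begin{proof}
Let $0\ne L\in V(\sigma)$ and $\rho=\|L\|_2^2$. Lemma \ref{lem:hopf} gives $Z\in\End(\sigma)$ with $LL^*/\rho=Z(\xi)$, $m_L$-almost everywhere. We may take $Z\geq0$, with $\Tr Z(\xi)\in\{0,1\}$.

Let $\psi$ be a bounded invariant Borel function that generates the invariant $\sigma$-algebra of $(\dG,\nu)$ modulo null sets. The scalar form of the lemma gives $\psi'$ with $\psi(\xi)=\psi'(\eta)$, $m_L$-almost everywhere. By Fubini's theorem there is $\eta$ such that $\psi=\psi'(\eta)$ and $Z\ne0$ on a set of positive $\nu$-measure. The level set $E=\{\psi=\psi'(\eta)\}$ is therefore an ergodic invariant set of positive measure, and $\one_EZ\ne0$.

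For small $\varepsilon$, the projection $\one_E\one_{[\varepsilon,1]}(Z)\in\End(\sigma)$ is non-zero and has fibres of rank at most $1/\varepsilon$. Its subprojections in $\End(\sigma)$ have constant rank on $E$. One of least positive rank is minimal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:KS}]
By Lemma \ref{lem:KS} there is a non-zero $L\in V(\sigma)$. Since $\sigma$ is irreducible, $\nu$ is ergodic and the fibre dimension $q$ is constant. Let $L'\in V(\sigma)$ and put $\rho'=\|L\|_2^2+\|L'\|_2^2$. Apply Lemma \ref{lem:hopf} to $LL^*/\rho'$ and to $L'L^*/\rho'$. As $\End(\sigma)=\BC$, we obtain
$$LL^*=a\rho'\cdot\mathrm{Id},\qquad L'L^*=a'\rho'\cdot\mathrm{Id},$$
with constants $a>0$ and $a'$. Taking traces shows that $q<\infty$. So $L$ is a positive multiple of a unitary wherever $\rho'>0$, and $L'=(a'/a)L$. Thus $\dim V(\sigma)=1$.

For an invariant set $E\subset\ddG$ one has $\one_EL\in V(\sigma)=\BC L$, so $m_L$ is ergodic. The antilinear involution $L\mapsto L(\eta,\xi)^*$ preserves $V(\sigma)$, so we may choose $L$ fixed by it. Lemma \ref{lem:KS} now gives the theorem, with $\rho=\|L\|_2^2$.
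\end{proof}

\subsection{Periods}

For $\tau\in\BR$, the twist $\sigma_{2i\tau}$ is again a boundary representation. The set $\Theta=\{\tau:\sigma_{2i\tau}\simeq\sigma\}$ is a subgroup of $\BR$.

\begin{lem}\label{lem:theta}
If $\sigma$ is as in Theorem \ref{thm:KS}, then $\Theta$ is discrete.
\end{lem}

\begin{proof}
Let $m$ be the current of Theorem \ref{thm:KS}. For $\tau\in\Theta$ there is a field of unitaries $W$ with $\sigma(g)W\sigma(g)^{-1}=e^{i\tau b_\bullet(g)}W$. Put $u=\det W$ and $\theta=q\tau$, so that $u(g^{-1}\xi)=e^{i\theta b_\xi(g)}u(\xi)$. By \eqref{eq:id2} and ergodicity,
\begin{equation}\label{eq:uu}
u(\xi)u(\eta)e^{-2i\theta(\xi|\eta)}\quad\text{is $m$-a.e.\ a constant of modulus one.}
\end{equation}
Moreover $u(\xi)e^{-i\theta t}$ is a $\Ga$-invariant eigenfunction of the flow. If $\theta\ne0$, its integral against $\omega\,dm\,dt$ vanishes.

Suppose that $0\ne\theta_j\to0$. We may assume that $u_j\to u_\infty$ weak-$*$ in $L^\infty(\nu)$. The limit is invariant, hence constant. The vanishing of the integrals gives $u_\infty\|m\|=0$. On the other hand, $u_j\otimes u_j\to u_\infty\otimes u_\infty$ weak-$*$, and $m\ll\nu\otimes\nu$. Integrating \eqref{eq:uu} against $\omega\,dm\,dt$ therefore gives $|u_\infty|^2=1$, a contradiction.
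\end{proof}

We define $p=0$ if $\Theta=\{0\}$, and otherwise $p>0$ by $\Theta=\frac{2\pi}{p}\mathbb Z$.

\begin{rem}\label{rem:surf}
Let $(\sigma,\alpha)$ be a unitary datum. Then $\nu$ has no atom. Otherwise it would be carried by one orbit, and the positive operator $K$ would have zero diagonal blocks, hence be zero.

If $p>0$, then \eqref{eq:uu} forces the cross-ratio $(\xi|\eta)+(\xi'|\eta')-(\xi|\eta')-(\xi'|\eta)$ into a fixed discrete subgroup of $\BR$, for almost all quadruples with $\rho>0$ on the four pairs. If $m(A\times B)>0$, such quadruples have positive measure in $A^2\times B^2$, by Cauchy--Schwarz. For a negatively curved closed surface with its orbit distance, take for $A,B$ small disjoint arcs. The cross-ratio is then small. It is also non-zero, being proportional to the Liouville measure of a box \cite{Ot}. So $p=0$ in that case.
\end{rem}

\section{Orthogonality relations}\label{s:orth}

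Fix a unitary datum $(\sigma,\alpha)$ with operator $K$, and let $(\pi,\cH)=\cL(\sigma,\alpha)$. Put $J=Q^*:\cH\to\cK$. Then
$$K=JQ,\qquad\pi(g)Q=Q\sigma_\alpha(g),\qquad\mu(f)=J^*fJ .$$
Primes denote the same objects for a second datum $(\sigma',\alpha)$.

\subsection{Estimates on translates}

For $F\in\cK$ put $F_g=e^{-\alpha|g|/2}\sigma_\alpha(g)F$. Then
\begin{equation}\label{eq:Fg}
F_g=e^{-\alpha(|g|-(\bullet|g))}\sigma(g)F,\qquad KF_g=e^{-\alpha(\bullet|g)}\sigma(g)KF .
\end{equation}
Constants may now depend on the data and on the fixed vectors $F,F'$. Lemma \ref{lem:sum} gives, for all $G\in\cK$ and $f\in\cC(\oG)$,
\begin{gather}
\sum_{g\in S_n}|\la F_g,G\ra|^2\le C\|G\|^2,\label{eq:bessel}\\
\sum_{g\in S_n}|\la(f-f(g))F_g,G\ra|^2\le\varepsilon_n(f)^2\|G\|^2,\qquad\varepsilon_n(f)\to0,\label{eq:loc}\\
\sum_{g\in S_n}\|\one_{\{(\bullet|g)\le k\}}F_g\|^2\le C_ke^{-2\alpha n},\qquad\sum_{g\in S_n}\|\one_{\{(\bullet|g)\le k\}}KF_g\|^2\le C_k .\label{eq:far}
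\end{gather}
For \eqref{eq:loc}, take $A_j=e^{-\alpha j}\operatorname{osc}_f(n-j-1)$ and use dominated convergence.

If $v=QF$, then $e^{-\alpha|g|/2}\la\pi(g)v,w\ra=\la F_g,Jw\ra$. So \eqref{eq:bessel} gives $\alpha(\pi)\le\alpha$, and \eqref{eq:unif} holds for $\pi$. It is therefore enough to prove Theorem \ref{thm:schur} for $v=QF$ and $v'=Q'F'$.

For a finitely supported function $\kappa$ on $\Ga$, define
$$Y[\kappa]=\sum_g\kappa(g)\,|F_g\ra\la F'_g|:\cK'\to\cK .$$
Then
\begin{equation}\label{eq:Ycoef}
\la Y[\kappa]J'w',Jw\ra=\sum_g\kappa(g)e^{-\alpha|g|}\la\pi(g)v,w\ra\overline{\la\pi'(g)v',w'\ra} .
\end{equation}
By \eqref{eq:bessel}, $\|Y[\kappa]\|\le C\sum_n\sup_{S_n}|\kappa|$.

\subsection{Weak limits are intertwiners}

Fix $\tau\in\BR$ and $f_2\in\cC(\oG)$, and put
$$\kappa_R(g)=\frac1R\one_{\{|g|\le R\}}e^{i\tau|g|}f_2(g^{-1}).$$
The operators $Y[\kappa_R]$, $R\geq1$, are uniformly bounded.

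\begin{lem}\label{lem:W}
Suppose that $Y[\kappa_R]\to W$ weakly along a sequence $R\to\infty$. Then $Y[f\kappa_R]\to fW$ along this sequence, for every $f\in\cC(\oG)$. Moreover $W$ intertwines the boundary representations $\sigma'$ and $\sigma_{2i\tau}$.
\end{lem}

\begin{proof}
By \eqref{eq:bessel} and \eqref{eq:loc}, both $fY[\kappa_R]$ and $Y[\kappa_R]f$ differ from $Y[f\kappa_R]$ by $o(1)$ in norm. This proves the first assertion, and shows that $fW=Wf$.

Let $\gamma\in\Ga$. For $x=\gamma g$ one has $\sigma_\alpha(\gamma)F_g=e^{-\frac\alpha2b_x(\gamma)}F_x$. Hence
$$\sigma_\alpha(\gamma)\,Y[\kappa]\,\sigma'_\alpha(\gamma)^*=Y\big[e^{-\alpha b_\bullet(\gamma)}\kappa(\gamma^{-1}\bullet)\big].$$
Now $|\gamma^{-1}x|=|x|+b_x(\gamma)$, and $f_2(x^{-1}\gamma)-f_2(x^{-1})\to0$ as $|x|\to\infty$. So
$$\sum_n\sup_{x\in S_n}\big|\kappa_R(\gamma^{-1}x)-e^{i\tau b_x(\gamma)}\kappa_R(x)\big|\longrightarrow0 .$$
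In the limit, $\sigma_\alpha(\gamma)W\sigma'_\alpha(\gamma)^*=e^{(i\tau-\alpha)b_\bullet(\gamma)}W$. Since $W$ commutes with functions, the left side equals $e^{-\alpha b_\bullet(\gamma)}\sigma(\gamma)W\sigma'(\gamma)^{-1}$. Thus $W\sigma'(\gamma)=\sigma_{2i\tau}(\gamma)W$.
\end{proof}

\subsection{Computation of the constant}

\begin{proof}[Proof of Theorem \ref{thm:schur}]
Take $\tau=0$, and let $W$ be any weak limit as in Lemma \ref{lem:W}. If $\sigma'\not\simeq\sigma$, then $W=0$, and \eqref{eq:Ycoef} proves the last assertion.

Suppose now that the two data coincide. Then $W=a\cdot\mathrm{Id}$ for a scalar $a$. By \eqref{eq:Ycoef}, the averages in the theorem tend to $a\la\mu(f_1)w',w\ra$ along the chosen sequence. Since $KF=Jv$ and $KF'=Jv'$, it remains to show that
\begin{equation}\label{eq:goal}
a\|m\|=\la f_2KF,KF'\ra .
\end{equation}

\emph{Step 1: a conservation law.} For $r\ge0$ and $\eta\in\dG$, the triple $(e,\eta,-r)$ is admissible. So $\sum_x\omega(x,x\eta,|x|-r)=1$. Insert this sum in the integral defining $\la f_2KF,KF'\ra$. Replace $\eta$ by $x^{-1}\eta$ in the term indexed by $x$, and use \eqref{eq:Fg}. We obtain
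$$\la f_2KF,KF'\ra=\sum_x\int\omega(x,\eta,|x|-r)f_2(x^{-1}\eta)e^{2\alpha(x|\eta)}\la KF_x(\eta),KF'_x(\eta)\ra\,d\nu(\eta).$$
On the support of $\omega$ the product $(x|\eta)$ is bounded. By \eqref{eq:id1}, $f_2(x^{-1}\eta)-f_2(x^{-1})\to0$ uniformly there as $|x|\to\infty$.

Let $\Phi$ be continuous with compact support in $\{(x,\eta)\in\oG\times\dG:(x|\eta)<\infty\}$, and put
$$I_R(\Phi)=\sum_x\kappa_R(x)\int\Phi(x,\eta)\la KF_x(\eta),KF'_x(\eta)\ra\,d\nu(\eta).$$
Average the identity above over $r\in[0,R]$. By the second bound in \eqref{eq:far}, each sphere contributes $O(1/R)$. So the spheres near $0$ and $R$ are negligible, and
$$\la f_2KF,KF'\ra=\lim_{R\to\infty}I_R(\Phi_0),\qquad\Phi_0(x,\eta)=e^{2\alpha(x|\eta)}\int\omega(x,\eta,t)\,dt .$$

\emph{Step 2: passing to the limit.} We claim that, along the chosen sequence,
\begin{equation}\label{eq:IR}
I_R(\Phi)\longrightarrow a\iint\Phi(\xi,\eta)\|K(\xi,\eta)\|_2^2\,d\nu(\xi)\,d\nu(\eta).
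\end{equation}
For $\Phi=\Phi_0$ the right side is $a\|m\|$, so the claim gives \eqref{eq:goal}.

Both sides of \eqref{eq:IR} are bounded by $C_k\|\Phi\|_\infty$ when $\Phi$ is supported in $\{(x|\eta)\le k\}$. By a partition of unity, we may assume that $\Phi(x,\eta)=f(x)h(\eta)$, where the supports $A\subset\oG$ of $f$ and $B\subset\dG$ of $h$ are disjoint. Choose an open set $A'\subset\dG$ that contains $A\cap\dG$ and whose closure is disjoint from $B$. The operator $K_0=\one_BK\one_{A'}$ is Hilbert--Schmidt.

The sets $A$ and $\dG\setminus A'$ are separated. By \eqref{eq:far} and Cauchy--Schwarz, replacing $F_x$ and $F'_x$ by $\one_{A'}F_x$ and $\one_{A'}F'_x$ changes $I_R(\Phi)$ by $O(R^{-1}\sum_ne^{-\alpha n})$. Hence
$$I_R(\Phi)=\Tr\big(K_0^*hK_0\,Y[f\kappa_R]\big)+o(1).$$
Since $K_0^*hK_0$ is of trace class, Lemma \ref{lem:W} shows that this tends to $a\Tr(K_0^*hK_0f)$. That is the right side of \eqref{eq:IR}, because $K$ is self-adjoint.
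\end{proof}

\subsection{Removing the average}

We use a theorem of Fr\'echet \cite{Fr}. If the forward translates of a bounded continuous function on $[0,\infty)$ form a relatively compact set for the uniform norm, then the function is the sum of a Bohr almost periodic function and a function tending to zero. Call such a function \emph{asymptotically almost periodic}.

For $v,w\in\cH$, let $M$ be the measure on $\BR$ that gives each $g\in\Ga$ the mass $e^{-\alpha|g|}|\la\pi(g)v,w\ra|^2$ at the point $|g|$. For $\psi\in\cC_c(\BR)$ put $N(r)=\int\psi(t-r)\,dM(t)$. By \eqref{eq:unif}, $N$ is bounded and uniformly continuous, and it depends continuously on $(v,w)$ in the uniform norm.

\begin{lem}\label{lem:aap}
The function $N$ is asymptotically almost periodic.
\end{lem}

\begin{proof}
We may assume that $v=QF$ and $w=QG$. We first show that for each $\varepsilon>0$ there are $r_0$ and finitely many bounded functions $u_i,u_i'$ with
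\begin{equation}\label{eq:rank}
\Big|N(r+r')-\sum_iu_i(r)u'_i(r')\Big|\le\varepsilon\qquad(r,r'\ge r_0).
\end{equation}

Let $r\geq0$ and let $r'$ be large. If $\psi(|g|-r-r')\ne0$, then $|g|\ge r$, so $(g,e,|g|-r)$ is admissible. Hence $\sum_y\omega(yg,y,|yg|-r)=1$. Put $x=yg$, so that $|g|=|x|+|y|-2(x|y)$. This gives
$$N(r+r')=\sum_{x,y\in\Ga}\Phi(x,|x|-r;\,y,|y|-r')\,|\la KF_x,G_y\ra|^2,$$
where
$$\Phi(x,t;y,t')=\omega(x,y,t)\,\psi\big(t+t'-2(x|y)\big)\,e^{2\alpha(x|y)} .$$
The function $\Phi$ is continuous, with compact support in the region $(x|y)<\infty$. By Corollary \ref{cor:pairs}, the weights $|\la KF_x,G_y\ra|^2$ have total mass on any compact subset of this region that is bounded uniformly in $r,r'$. Using a partition of unity, we may therefore replace $\Phi$ by a product $\varphi(x,t)\varphi'(y,t')$ of compactly supported functions whose supports project to separated sets $A,B\subset\oG$.

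Choose open sets $A',B'\subset\dG$ with disjoint closures, containing $A\cap\dG$ and $B\cap\dG$ respectively. Then $K_0=\one_{B'}K\one_{A'}$ is Hilbert--Schmidt, and
$$K-K_0=K\one_{\dG\setminus A'}+\one_{\dG\setminus B'}K\one_{A'} .$$
Let $K_1$ have finite rank. By \eqref{eq:bessel} and the first bound in \eqref{eq:far},
$$\Big(\sum_{\substack{x\in A\cap S_n\\y\in B\cap S_{n'}}}|\la(K-K_1)F_x,G_y\ra|^2\Big)^{1/2}\le C\big(e^{-\alpha n}+e^{-\alpha n'}+\|K_0-K_1\|_2\big).$$
Only boundedly many $n\simeq r$ and $n'\simeq r'$ occur. So for large $r,r'$ we may replace $K$ by a suitable $K_1$, with as small an error as we wish. Expanding $|\la K_1F_x,G_y\ra|^2$ then gives a finite sum of products $u_i(r)u_i'(r')$. The factors are bounded by \eqref{eq:bessel}. This proves \eqref{eq:rank}.

For $r\ge2r_0$, write $r+t=(r-r_0)+(t+r_0)$. By \eqref{eq:rank}, the translates $N(r+\cdot)$ lie within $\varepsilon$ of a bounded subset of a finite-dimensional space. Those with $r\le2r_0$ form a compact set, by uniform continuity. So the set of forward translates is totally bounded.
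\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Write $N=N_0+o(1)$ with $N_0$ almost periodic. For $\tau\in\BR$,
$$\frac1R\int_0^Re^{i\tau r}N(r)\,dr=\Big(\int\psi(t)e^{-i\tau t}dt\Big)\frac1R\int_{[0,R]}e^{i\tau t}\,dM(t)+O(1/R).$$
If $\tau\notin\Theta$, this tends to zero by Lemma \ref{lem:W} and \eqref{eq:Ycoef}, first for $v\in Q\cK$ and then for all $v$ by density. If $\tau=0$, it tends to $\alpha\beta\int\psi$ by Theorem \ref{thm:schur}. In view of Lemma \ref{lem:theta}, $N_0$ is constant if $p=0$ and $p$-periodic if $p>0$, with mean $\alpha\beta\int\psi$.

This holds for every $\psi$. So if $p=0$, the translates $M(r+\cdot)$ converge vaguely to $\alpha\beta\,dt$. If $p>0$, the translates $M(kp+\cdot)$ converge vaguely to a $p$-periodic measure $M_\infty$ with mass $\alpha\beta p$ per period.

Finally, $B(r)=\int_{t\le r}e^{\alpha(t-r)}dM(t)$, and the tail of this integral is uniformly small by \eqref{eq:unif}. This gives the stated limits, the exceptional $r$ being the atoms of $M_\infty$. The upper bound on $B$ follows from \eqref{eq:unif}. The lower bound holds because, for large $r$, the mass of $M$ on $[r-3p-1,r]$ is bounded below.
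\end{proof}

\section{The classification}\label{s:class}

\subsection{The Patterson--Sullivan measure of a representation}

\begin{prop}\label{prop:exist}
Let $(\pi,\cH)$ be a unitary representation, and let $\alpha>0$ with $\alpha\ge\alpha(\pi)$. Suppose that, for some $v,w\in\cH$,
$$\limsup_{R\to\infty}\frac1R\sum_{|g|\le R}e^{-\alpha|g|}|\la\pi(g)v,w\ra|^2>0 .$$
Then $\pi$ contains a Langlands quotient $\cL(\sigma,\alpha)$.
\end{prop}

\begin{proof}
\emph{Step 1: a conformal operator-valued measure.} For $f\in\cC(\oG)$ put
$$\mu_R(f)=\frac1R\sum_{|g|\le R}e^{-\alpha|g|}f(g)\,|\pi(g)v\ra\la\pi(g)v| .$$
By \eqref{eq:unif}, these positive maps are uniformly bounded for $R\geq1$. Along a suitable sequence they converge, in the weak operator topology, to a positive map $\mu$ with $\la\mu(\one)w,w\ra>0$. It vanishes on finitely supported functions, so it factors through $\cC(\dG)$. The substitution $x=\gamma g$ alters the range of summation only within boundedly many spheres. Hence
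\begin{equation}\label{eq:conf}
\pi(\gamma)\mu(f)\pi(\gamma)^{-1}=\mu\big(e^{-\alpha b_\bullet(\gamma)}f\circ\gamma^{-1}\big).
\end{equation}

\emph{Step 2: dilation.} Let $\cK$ be the Naimark dilation of $\mu$. It is the Hausdorff completion of $\cC(\dG)\otimes\cH$ for the form
$$\la f\otimes u,f'\otimes u'\ra=\la\mu(f\overline{f'})u,u'\ra .$$
Put $Ju=\one\otimes u$. Then $\mu(f)=J^*fJ$, and the vectors $fJu$ span a dense subspace. By \eqref{eq:conf} and \eqref{eq:id1}, the formula
$$\sigma(\gamma)(f\otimes u)=\big(e^{-\frac\alpha2b_\bullet(\gamma)}f\circ\gamma^{-1}\big)\otimes\pi(\gamma)u$$
defines a boundary representation, and $J\pi(\gamma)=\sigma_{-\alpha}(\gamma)J$. Taking adjoints gives $\pi(\gamma)J^*=J^*\sigma_\alpha(\gamma)$. So $K=JJ^*$ is a non-zero positive operator that intertwines $\sigma_\alpha$ with $\sigma_{-\alpha}$.

\emph{Step 3: the Hilbert--Schmidt property.} Let $f,f'\in\cC(\oG)$ be non-negative, with disjoint supports. For positive operators $S,T$, put $\Tr(ST)=\|S^{1/2}T^{1/2}\|_2^2\in[0,\infty]$. This is symmetric in $S$ and $T$. By Fatou's lemma, it is lower semicontinuous in each variable for the weak operator topology. Therefore
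$$\|f^{1/2}Kf'^{1/2}\|_2^2=\Tr\big(\mu(f)\mu(f')\big)\le\sup_{R,R'\ge1}\Tr\big(\mu_R(f)\mu_{R'}(f')\big).$$
The last trace equals
$$\frac1{RR'}\sum_{|x|\le R,\ |y|\le R'}f(x)f'(y)e^{-\alpha(|x|+|y|)}|\la\pi(x)v,\pi(y)v\ra|^2 .$$
The product $(x|y)$ is bounded on the supports. By Corollary \ref{cor:pairs}, each pair of spheres contributes $O(1/RR')$, so the supremum is finite. Thus $K$ is a Knapp--Stein operator.

\emph{Step 4: an irreducible component.} By Lemma \ref{lem:KS}, $V(\sigma)\ne0$. Proposition \ref{prop:atom} gives a projection $E\in\End(\sigma)$ onto an irreducible boundary representation $\sigma^E$. Since the vectors $fJu$ span a dense subspace, $EJ\ne0$. So $EKE=(EJ)(EJ)^*$ is a non-zero positive Knapp--Stein operator for $\sigma^E$. The map $J^*:E\cK\to\cH$ intertwines $\sigma^E_\alpha$ with $\pi$, and $\|J^*F\|^2=\la EKEF,F\ra$. It therefore induces an isometric embedding of $\cL(\sigma^E,\alpha)$ in $\pi$.
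\end{proof}

\subsection{Proofs of the main theorems}

We use the elementary fact that, for a positive measure $M$ on $[0,\infty)$, the convergence $R^{-1}M([0,R])\to a$ implies $\varepsilon\int e^{-\varepsilon t}dM\to a$ as $\varepsilon\downarrow0$.

\begin{proof}[Proof of Theorem \ref{thm:class}]
Let $\pi=\cL(\sigma,\alpha)$. By Theorem \ref{thm:KS}, its equivalence class depends only on that of $(\sigma,\alpha)$. We have seen that $\alpha(\pi)\le\alpha$. Theorem \ref{thm:schur} shows that $(s-\alpha)\cP(v,w;s)$ has a positive limit for all non-zero $v,w$. So $\alpha(\pi)=\alpha$, and $\pi$ is positively recurrent.

By the same theorem, for all $v',w'\in\cH$,
$$\frac1R\sum_{|g|\le R}e^{-\alpha|g|}\overline{\la\pi(g)v',w'\ra}\,\pi(g)\longrightarrow\frac1{\|m\|}\,|\mu(\one)w'\ra\la\mu(\one)v'|$$
in the weak operator topology. Since $\mu(\one)$ has dense range, $\pi(\Ga)''$ contains all rank one operators. Hence $\pi$ is irreducible.

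Suppose that $\cL(\sigma,\alpha)\simeq\cL(\sigma',\alpha')$. Then $\alpha=\alpha'$, and the two representations have a common non-zero coefficient. Comparing the two parts of Theorem \ref{thm:schur} gives $\sigma\simeq\sigma'$.

Finally, let $\pi$ be irreducible and positively recurrent. By the fact recalled above, the hypothesis of Proposition \ref{prop:exist} holds with $\alpha=\alpha(\pi)$. So $\pi$ is a Langlands quotient.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dec}]
Take a maximal orthogonal family of subrepresentations of the form $\cL(\sigma^i,\alpha)$, and let $\pi_0$ be the orthogonal complement of their sum. Then $\alpha(\pi_0)\le\alpha$ by \eqref{eq:unif}. By maximality and Proposition \ref{prop:exist}, the averages of the coefficients of $\pi_0$ tend to zero.

Suppose that $v$ and $w$ have only finitely many non-zero components, and expand $|\la\pi(g)v,w\ra|^2$. The weighted averages of the terms involving $\pi_0$ tend to zero, by Cauchy--Schwarz and \eqref{eq:unif}. Those of the other terms converge by Theorem \ref{thm:schur}. The bound \eqref{eq:unif} extends the convergence to all $v,w$. The residue therefore exists.
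\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:disc}]
Theorem \ref{thm:exp} gives $\alpha(\pi_\phi)=\alpha$. Summation by parts shows that Proposition \ref{prop:exist} applies. For the second assertion, $\Lambda$ with the restricted distance satisfies our standing assumptions and has purely exponential growth \cite{Coo}. So $\phi|_\Lambda$ satisfies the hypothesis with $\alpha=\delta_\Lambda-2t$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:smooth}]
Consider the standard Borel space of irreducible representations on a fixed Hilbert space, and fix a non-zero vector. It is cyclic for each of them, so $\alpha(\pi)$ and the residue at this vector are Borel functions of $\pi$. The residue is positive exactly when $\pi$ is positively recurrent. In that case, normalise $K$ by $\|m\|=1$. Theorem \ref{thm:schur} then determines $\mu$ from $\pi$ in a Borel way that is compatible with equivalence.

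Fix a sequence of pairs $(f_i,f_i')$ of non-negative continuous functions on $\dG$ with disjoint supports, such that the sets $\{f_i>0\}\times\{f'_i>0\}$ cover $\ddG$. The operators $S_i=\mu(f_i)\mu(f'_i)=Qf_iKf'_iQ^*$ are Hilbert--Schmidt. They are not all zero, because $\Tr(\mu(f_i)\mu(f_i'))=\|f_i^{1/2}Kf_i'^{1/2}\|_2^2$ and $m\ne0$. Put
$$T_\pi=\sum_i\frac{2^{-i}S_i^*S_i}{1+\|S_i\|_2^2},\qquad\chi_\pi(g)=\Tr\big(T_\pi\pi(g)\big).$$
The function $\chi_\pi$ is Borel in $\pi$ and depends only on its class. It is a non-zero positive definite function whose cyclic representation is a multiple of $\pi$. So it determines the class of $\pi$.
\end{proof}

\end{document}
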